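\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title[Energy-critical waves in four-dimensional domains]{Global Shatah--Struwe solutions for the energy-critical wave equation in four-dimensional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
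\begin{abstract}
We consider the defocusing cubic wave equation, which is energy-critical in four space dimensions, in an arbitrary smooth bounded domain with Dirichlet or Neumann boundary conditions. Weak damping and a non-autonomous perturbation are allowed, but not required. We show that every initial datum of finite energy gives rise to a unique global Shatah--Struwe solution. Blair, Smith, and Sogge proved this for small data and left the case of large data open. The proof combines a continuation argument in light cones with a Strichartz estimate which uses dispersion along the boundary over many reflections.
\end{abstract}

\maketitle

\section{Introduction.}
This paper deals with the global solvability, for large data, of the problem governed by the equation
\begin{equation}\label{eq:main}
u_{tt}+\gamma u_t-\Delta u+u^3=f(t,x,u)
\end{equation}
in a smooth bounded domain $\Omega\subset\R^4$. Here $\gamma\geq0$ and $f$ is a term of lower order. The central case is the conservative equation
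\begin{equation}\label{eq:cons}
u_{tt}-\Delta u+u^3=0.
\end{equation}
We prove global well-posedness in the energy space, for both Dirichlet and Neumann conditions, with no assumption on the shape of $\Omega$.

In the whole space, global existence for the defocusing energy-critical wave equation is due to Struwe \cite{Struwe}, Grillakis \cite{Grillakis}, and Shatah and Struwe \cite{SS93,SS94}. Smith and Sogge \cite{SmSo95} treated the exterior of a strictly convex obstacle. For general three-dimensional domains, where the critical power is five, the problem was solved by Burq, Lebeau, and Planchon \cite{BLP} in the Dirichlet case and by Burq and Planchon \cite{BP} in the Neumann case. The Strichartz estimates behind these results were then applied to weakly damped equations. Kalantarov, Savostianov, and Zelik \cite{KSZ} constructed the global attractor for Shatah--Struwe solutions, and Bana\'skiewicz and Kalita \cite{BK} studied non-autonomous subquintic nonlinearities.

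Less is known in dimension four. Blair, Smith, and Sogge \cite{BSS} proved that in any smooth domain
\begin{equation}\label{eq:bss}
\norm{w}_{L^3(0,1;L^6)}\leq C\left(\norm{(w(0),w_t(0))}_{H^1\times L^2}+\norm{w_{tt}-\Delta w}_{L^1(0,1;L^2)}\right),
\end{equation}
and deduced global existence for \eqref{eq:cons} with small data. They left the case of arbitrary data open, see the end of \cite[Section 3]{BSS}. The difficulty is that $L^3(L^6)$ lies exactly on the border of their range of exponents, whereas the large data argument needs a norm beyond it. Stronger linear estimates are available if the boundary is strictly concave \cite{SmSo95} or strictly convex, see Ivanovici, Lebeau, and Planchon \cite{ILP}, the same authors with Lascar \cite{ILLP}, and, for the Neumann condition, Ivanovici and S\'anchez Sanz \cite{IS}. These works rely on parametrices which require a definite second fundamental form. To our knowledge, the large data problem in a general domain has remained open.

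We solve it in Theorem \ref{thm:main}; exterior domains, which are also considered in \cite{BSS}, are covered by Corollary \ref{cor:ext}. Our final step resembles the argument of \cite[Section 5]{BK}, which follows \cite{KSZ}. There the linear Strichartz estimate, with a constant that is uniform on short intervals, is converted into an inequality of the type $Y\leq C+\epsilon Y^p$ for a Strichartz norm $Y$, and a continuation argument bounds $Y$. In \cite{BK} the small factor $\epsilon$ is a power of the length of the time interval and comes from subcriticality. Here it will be a power of the potential energy in a light cone. This quantity is small near the tip by a Morawetz identity, as in \cite{Grillakis,SS93,BLP,BP}. To extract it we prove in Theorem \ref{thm:str} that \eqref{eq:bss} holds with $L^p(L^q)$ on the left-hand side for all $73/27<p\leq3$ and $1/p+4/q=1$.

For this linear estimate we reflect the solution across the boundary and split it according to the angle of incidence, following Smith and Sogge \cite{SmSo07} and \cite{BSS}. Waves with angle about $\theta$ obey the free estimates for time $\theta$. This fact is essentially contained in \cite{BSS}, and we give a short proof in Lemma \ref{lem:trans}. It was noted in \cite[Section 7]{SmSo07} that further progress requires tangential dispersion over longer times. Our main observation, Lemma \ref{lem:kernel}, is that over a time $T\gg\theta$ the tangential velocity of a glancing wave is determined up to an error $T^2$, however often it is reflected. We then let $\theta$ and $T$ depend on the height of the level set being estimated. Such a subdivision goes back to Huxley \cite{Huxley} and was used for Lipschitz metrics by Koch, Smith, and Tataru \cite{KST}. We also borrow the regularization of coefficients from Tataru \cite{Tataru} and the treatment of wave packets by commutators from Koch and Tataru \cite{KT}.

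Two questions are not addressed here. One is the critical equation in dimensions five and higher, for which the gain given by our method is too small. The other is the long time behavior for $\gamma>0$.

The paper is organized in the following way. Section \ref{sec:2} fixes the notation and Section \ref{sec:3} contains the assumptions and the notion of solution. The linear estimate is proved in Section \ref{sec:4}. Section \ref{sec:5} concerns local solutions and the non-concentration of their potential energy, and Section \ref{sec:6} contains the main theorem. The known results on which we rely are stated in Section \ref{sec:7}.

\section{Preliminaries.}\label{sec:2}
Throughout, $\Omega\subset\R^4$ is a bounded domain of class $C^\infty$, and either the Dirichlet or the Neumann condition is fixed. We put $V=H^1_0(\Omega)$ in the first case and $V=H^1(\Omega)$ in the second. The energy space is $\E=V\times L^2$. The operator $A=(1-\Delta)^{1/2}$, taken with the chosen boundary condition, has domain $V$.

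By $(\cdot,\cdot)$ and $\norm{\cdot}$ we mean the scalar product and the norm of $L^2$, over $\Omega$ or $\R^4$ depending on the context. We write $\Box=\partial_t^2-\Delta$, $D=-i\nabla$, $\langle s\rangle=(1+|s|^2)^{1/2}$, and $B_r=\{|x|<r\}$. The notation $X\lesssim Y$ means $X\leq CY$ with a constant independent of the frequencies, angles, and time scales involved.

We will use the embedding $V\hookrightarrow L^4$ and the following case of the H\"older inequality:
\begin{equation}\label{eq:interp}
\norm{u}_{L^6}^3\leq\norm{u}_{L^4}^{1/5}\,\norm{u}_{L^{56/9}}^{14/5}.
\end{equation}

\section{Problem definition and assumptions.}\label{sec:3}
For real $(u_0,u_1)\in\E$ we study the problem
\begin{equation}\label{eq:prblm}
\begin{cases}
u_{tt}+\gamma u_t-\Delta u+u^3=f(t,x,u)\ \text{ in }(0,\infty)\times\Omega,\\
u=0\ \text{ or }\ \partial_{\mathbf n}u=0\ \text{ on }(0,\infty)\times\partial\Omega,\\
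u(0)=u_0,\quad u_t(0)=u_1.
\end{cases}
\end{equation}
Our assumptions are the following.
\begin{itemize}
\item[(H1)] $\gamma\geq0$ is a constant.
\item[(H2)] $f:[0,\infty)\times\Omega\times\R\to\R$ is measurable and $f(\cdot,\cdot,0)\in L^1_{loc}([0,\infty);L^2)$.
\item[(H3)] $|f(t,x,r)-f(t,x,s)|\leq C(1+|r|+|s|)|r-s|$ for all $t,x,r,s$.
\end{itemize}

\begin{remark}
The choice $\gamma=0$, $f=0$ gives \eqref{eq:cons}. Another example is $f=g(t,x)+u^2\sin t$ with $g\in L^1_{loc}([0,\infty);L^2)$. By (H3), the map $u\mapsto f(t,\cdot,u)$ is Lipschitz from bounded sets of $V$ to $L^2$, uniformly in $t$.
\end{remark}

\begin{definition}
A function $u$ is a Shatah--Struwe solution of \eqref{eq:prblm} on $[0,\tau)$ if $(u,u_t)\in C([0,\tau);\E)$, $u\in L^3_{loc}([0,\tau);L^6)$, the initial conditions hold, and for every $v\in V$
$$
\frac{d}{dt}(u_t,v)+(\nabla u,\nabla v)+(\gamma u_t+u^3-f(t,\cdot,u),v)=0
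$$
in the sense of distributions on $(0,\tau)$.
\end{definition}

\section{Strichartz estimate for the linear problem.}\label{sec:4}
The goal of this section is the following result.

\begin{theorem}\label{thm:str}
Let $73/27<p\leq3$ and $1/p+4/q=1$. There exists $C>0$ with the following property. If $I$ is a compact interval with $|I|\leq1$, $t_0\in I$, $F\in L^1(I;L^2)$, and $w$ is the weak solution of $\Box w=F$ with the chosen boundary condition and data in $\E$ at $t_0$, then
\begin{equation}\label{eq:str}
\norm{(w,w_t)}_{C(I;\E)}+\norm{w}_{L^p(I;L^q)}\leq C\left(\norm{(w(t_0),w_t(t_0))}_{\E}+\norm{F}_{L^1(I;L^2)}\right).
\end{equation}
\end{theorem}

We will use it with $(p,q)=(3,6)$ and $(p,q)=(14/5,56/9)$.

\subsection{Auxiliary problem in the whole space.}
We write $x=(y,z)\in\R^3\times\R$, with dual variable $\xi=(\eta,\zeta)$. Let $G(y,z)$ be a smooth, real, symmetric, positive definite $3\times3$ matrix, equal to the identity outside a compact set. Define
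\begin{align*}
L&=\partial_t^2-\partial_z^2-\dv_y\big(G(y,|z|)\nabla_y\big),\\
L_\pm&=\partial_t^2+P_\pm,\qquad P_\pm=-\partial_z^2-\dv_y\big(G(y,\pm z)\nabla_y\big).
\end{align*}
The coefficients of $L$ are smooth in $y$ but only Lipschitz in $z$. Those of $L_\pm$ are smooth.

Fix $K\geq4$ and let $\lambda\geq1$. Constants may depend on $G$, $K$, the exponents, and fixed cutoff functions. We say that a function \emph{has frequencies in} $\Sigma\subset\R^4$ if its Fourier transform in $x$ is supported in $\lambda\Sigma$.

\begin{definition}
A function $v\in C^2([0,1];L^2(\R^4))$ is a \emph{normalized wave} if it has frequencies in $\{K^{-1}\leq|\xi|\leq K\}$ and
$$
\norm{v(t)}+\lambda^{-1}\norm{v_t(t)}+\lambda^{-1}\norm{Lv(t)}\leq1\quad\text{for }t\in[0,1].
$$
\end{definition}

Fix an even $\beta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Fix also a radial $\beta_1\in C_c^\infty(\R^3)$, supported in $\{(4K)^{-1}\leq|\eta|\leq2K\}$ and equal to $1$ on $\{(2K)^{-1}\leq|\eta|\leq K\}$. Both functions are real. We use two parameters
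\begin{equation}\label{eq:param}
\lambda^{-1/3}\leq\theta\leq T\leq T_0,
\end{equation}
where $T_0\leq(4K)^{-1}$ is a small constant, and we put
$$
\Pi=\beta\big(D_z/(\lambda\theta)\big)\,\beta_1(D_y/\lambda).
$$
For a normalized wave $\Pi v=\beta(D_z/(\lambda\theta))v$. We call $\Pi v$ the glancing part of $v$, and $v-\Pi v$ the transversal part.

\subsection{The transversal part.}
In this subsection $\lambda^{-1/3}\leq\vartheta\leq2K$ and $\mu=\lambda\vartheta$. Moreover, $I\subset[0,1]$ is an interval with $|I|\leq\vartheta$, and $\mathcal L$ is any of the operators $L,L_+,L_-$, with matrix of coefficients $\mathcal G$.

By a \emph{$\vartheta$-cutoff} we mean an operator $\Phi=\varphi_1(D/\lambda)\varphi_2(D_z/\mu)$ with fixed real functions $\varphi_1\in C_c^\infty(\R^4\setminus\{0\})$ and $\varphi_2\in C_c^\infty(\R\setminus\{0\})$. Its convolution kernel $k$ satisfies $\int|\partial_y^\alpha k|(1+\mu|x|)\,dx\lesssim\lambda^{|\alpha|}$. We have $[\mathcal L,\Phi]=\dv_y[\Phi,\mathcal G]\nabla_y$, and $[\Phi,\mathcal G]$ has the kernel $k(x-x')(\mathcal G(x')-\mathcal G(x))$. Since $\mathcal G$ is Lipschitz, the Schur test gives
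\begin{equation}\label{eq:comm}
\norm{[\mathcal L,\Phi]}_{L^2\to L^2}\lesssim\lambda^2\mu^{-1}+\lambda\lesssim\lambda\vartheta^{-1}.
\end{equation}
In the same way $\norm{[\mathcal L,\varphi_1(D/\lambda)]}_{L^2\to L^2}\lesssim\lambda$.

\begin{lemma}\label{lem:smoothing}
Let $w\in C^2(I;L^2)$ take values in the range of a $\vartheta$-cutoff, and suppose that $\norm{w}+\lambda^{-1}\norm{w_t}+\vartheta\lambda^{-1}\norm{\mathcal Lw}\lesssim1$ on $I$. Then for every $\alpha$ and $j$
$$
\sup_{z_0\in\R}\norm{\partial_y^\alpha\partial_z^jw(\cdot,\cdot,z_0)}_{L^2(I\times\R^3)}\lesssim\lambda^{|\alpha|}\mu^j\vartheta^{-1/2}.
$$
\end{lemma}

\begin{proof}
For $\epsilon\in(0,1]$ let $m(z)=\arctan(\epsilon\mu(z-z_0))$ and $\omega(z)=\langle\epsilon\mu(z-z_0)\rangle^{-2}$. Then $m'=\epsilon\mu\omega$ and $|m'''|\leq2\epsilon^3\mu^3\omega$. The operator $M=m\partial_z+m'/2$ is skew-symmetric and $\norm{Mw}\lesssim\mu$. Integration by parts gives
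$$
\operatorname{Re}(\mathcal Lw,Mw)=\frac{d}{dt}\operatorname{Re}(w_t,Mw)+\int\Big(m'|w_z|^2-\frac{m'''}4|w|^2-\frac m2\,\partial_z\mathcal G\,\nabla_yw\cdot\overline{\nabla_yw}\Big)dx.
$$
We integrate over $I$ and use $|I|\lambda^2\leq\lambda\mu$ to get
\begin{equation}\label{eq:mult}
\epsilon\int_I\int\omega\Big(|w_z|^2-\frac{\epsilon^2\mu^2}{2}|w|^2\Big)dx\,dt\lesssim\lambda.
\end{equation}
By the frequency localization, for every $j\geq0$ there is a Schwartz function $k_j$ such that
\begin{equation}\label{eq:repr}
\partial_z^jw(t,y,z)=\mu^{j}\int k_j(\mu(z-z'))\,w_z(t,y,z')\,dz'.
\end{equation}
Since $\omega(z)\leq2\langle\mu(z-z')\rangle^2\omega(z')$, the case $j=0$ implies $\mu^2\int\omega|w|^2\lesssim\int\omega|w_z|^2$ uniformly in $\epsilon$. Fixing a small $\epsilon$, we deduce from \eqref{eq:mult} that $\int_I\int\omega|w_z|^2\lesssim\lambda$.

Now \eqref{eq:repr} with $z=z_0$ and the Cauchy--Schwarz inequality bound the norm in the statement, for $\alpha=0$, by $C\mu^{j-1/2}\lambda^{1/2}=C\mu^j\vartheta^{-1/2}$. Each derivative in $y$ costs at most $C\lambda$.
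\end{proof}

\begin{lemma}\label{lem:trans}
Let $2<p_1<\infty$, $2/p_1+3/q_1=3/2$, and $\kappa=2-4/q_1-1/p_1$. Under \eqref{eq:param}, every normalized wave satisfies
$$
\norm{v-\Pi v}_{L^{p_1}(0,1;L^{q_1})}\lesssim\lambda^{\kappa}\theta^{-1/p_1}.
$$
\end{lemma}

\begin{proof}
Let $\varphi(s)=\beta(s)-\beta(2s)$. The function $v-\Pi v$ is the sum of the functions $w=\varphi(D_z/\mu)v$ over $\vartheta=2\theta,4\theta,\ldots$ with $\vartheta\leq2K$. It is enough to show that
\begin{equation}\label{eq:short}
\norm{w}_{L^{p_1}(I;L^{q_1})}\lesssim\lambda^\kappa\quad\text{if }|I|\leq\vartheta.
\end{equation}
Indeed, the norm over $(0,1)$ is then $O(\lambda^\kappa\vartheta^{-1/p_1})$, and these bounds form a geometric series.

By \eqref{eq:comm}, Lemma \ref{lem:smoothing} applies to $w$ with $\mathcal L=L$. We cut $w$ into two pieces which approximately solve equations with smooth coefficients. Let $h(z)=\int_{-\infty}^zh'$, where $h'$ is an even Schwartz function with integral one whose Fourier transform is supported in $[-1/4,1/4]$. Put $h_\pm(z)=h(\pm\mu z)$ and $w_\pm=h_\pm w$, so that $w=w_++w_-$. By symmetry it suffices to estimate $w_+$.

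The function $w_+$ has frequencies in $\{\vartheta/4\leq|\zeta|\leq3\vartheta,\ (2K)^{-1}\leq|\xi|\leq2K\}$, so $w_+=\Phi w_+$ for a suitable $\vartheta$-cutoff $\Phi$. Hence $L_+w_+=F+\Phi R$, where
$$
F=\Phi(h_+Lw)+[L_+,\Phi]w_+,\qquad R=-2h_+'w_z-h_+''w+h_+(L_+-L)w.
$$
We represent $w_+$ by the Duhamel formula for $L_+$ and apply $\Phi$ to it. We have $\norm{\nabla_{t,x}w_+}\lesssim\lambda$ and, by \eqref{eq:comm}, $\norm{F}_{L^1(I;L^2)}\lesssim\lambda$. So by Theorem \ref{thm:smooth} the data and $F$ contribute $O(\lambda^\kappa)$ to \eqref{eq:short}.

It remains to treat $R$. The coefficients of $L_+-L$ vanish for $z\geq0$ and are $O(|z|)$ for $z<0$, where $|zh_+(z)|\lesssim\mu^{-1}\langle\mu z\rangle^{-2}$. By Lemma \ref{lem:smoothing},
$$
\norm{R(\cdot,\cdot,z)}_{L^2(I\times\R^3)}\lesssim(\mu^2+\lambda^2\mu^{-1})\,\vartheta^{-1/2}\langle\mu z\rangle^{-2}.
$$
Since $\vartheta\geq\lambda^{-1/3}$, we have $\lambda^2\mu^{-1}\leq\mu^2$, and therefore
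\begin{equation}\label{eq:R}
\norm{\langle\mu z\rangle R}_{L^2(I\times\R^4)}\lesssim\mu^{3/2}\vartheta^{-1/2}.
\end{equation}
If $\norm{g}=1$, then $\Phi e^{\pm it\sqrt{P_+}}g$ satisfies the assumptions of Lemma \ref{lem:smoothing} with $\mathcal L=L_+$. This follows from \eqref{eq:comm} and $\norm{\sqrt{P_+}\,\Phi}_{L^2\to L^2}\lesssim\lambda$. Thus $\norm{\langle\mu z\rangle^{-1}\Phi e^{\pm it\sqrt{P_+}}g}_{L^2(I\times\R^4)}\lesssim(\mu\vartheta)^{-1/2}$. By duality, for every function $\widetilde R$,
$$
\Big\|\int_Ie^{\mp is\sqrt{P_+}}\Phi\widetilde R(s)\,ds\Big\|\lesssim(\mu\vartheta)^{-1/2}\norm{\langle\mu z\rangle\widetilde R}_{L^2(I\times\R^4)}.
$$
Theorem \ref{thm:smooth} now gives
$$
\Big\|\int_I\Phi\,\frac{\sin((t-s)\sqrt{P_+})}{\sqrt{P_+}}\,\Phi\widetilde R(s)\,ds\Big\|_{L^{p_1}(I;L^{q_1})}\lesssim\lambda^{\kappa-1}(\mu\vartheta)^{-1/2}\norm{\langle\mu z\rangle\widetilde R}_{L^2(I\times\R^4)}.
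$$
As $p_1>2$, Theorem \ref{thm:CK} allows us to restrict the integral to $s<t$. By \eqref{eq:R}, the contribution of $R$ is at most $C\lambda^{\kappa-1}\mu\vartheta^{-1}=C\lambda^\kappa$, and \eqref{eq:short} follows.
\end{proof}

\subsection{The glancing part.}
Assume \eqref{eq:param}. Let $G_T$ be the convolution of $G(y,|z|)$ in $z$ with a standard nonnegative mollifier of width $(\lambda T)^{-1}$. The matrix $G_T$ is uniformly positive definite, its derivatives in $y$ are bounded, and
\begin{equation}\label{eq:GT}
|G_T(y,z)-G(y,|z|)|\lesssim(\lambda T)^{-1},\qquad|\partial_y^\alpha\partial_z^jG_T|\lesssim(\lambda T)^{j-1}\quad\text{for }j\geq1.
\end{equation}
Fix a real radial $\chi\in C_c^\infty(\R^4\setminus\{0\})$ equal to $1$ for $(8K)^{-1}\leq|\xi|\leq8K$. Put
$$
a(x,\xi)=\chi(\xi)\big(\zeta^2+G_T(x)\eta\cdot\eta\big)^{1/2},\qquad H=\lambda\Op(a),
$$
where $\Op(b)=b^w(x,D/\lambda)$ is the Weyl quantization. Let $S$ be the class of symbols satisfying
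$$
|\partial_y^\alpha\partial_z^j\partial_\xi^{\alpha'}b|\leq C_{\alpha j\alpha'}(\lambda T)^j
$$
uniformly in all parameters. By \eqref{eq:GT}, both $a$ and $\partial_za$ belong to $S$. By Lemma \ref{lem:calc}, operators with symbols in $S$ are uniformly bounded on $L^2$. In particular $H$ is bounded and self-adjoint.

\begin{lemma}\label{lem:kernel}
If $T_0$ is small enough, then for $0<|t|\leq T$
$$
\norm{\Pi e^{-itH}\Pi}_{L^1\to L^\infty}\lesssim\lambda^4\theta\left(\frac1{\lambda|t|}+T^4\right).
$$
\end{lemma}

\begin{proof}
Taking adjoints, we may assume $t>0$. Set
$$
\sigma=T^2+(\lambda t)^{-1/2}.
$$
We have to bound the kernel by $C\lambda^4\theta\sigma^2$. The Bernstein inequality gives the bound $C\lambda^4\theta$, so we may assume that $\sigma$ is smaller than a fixed constant. In particular $\lambda t\geq1$.

\emph{Step 1. Wave packets.} Fix $x_0=(y_0,z_0)$. A smooth partition of unity in $\eta$, subordinate to cubes of size comparable to $\sigma$ centered at the points $\nu\in\sigma\mathbb Z^3$, gives
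\begin{equation}\label{eq:packets}
\Pi\delta_{x_0}=\sum_\nu g_\nu,\qquad g_\nu=\lambda^4\theta\sigma^3e^{i\lambda\nu\cdot(y-y_0)}\psi_\nu\big(\lambda\sigma(y-y_0),\lambda\theta(z-z_0)\big).
\end{equation}
Here $(5K)^{-1}\leq|\nu|\leq3K$, and the functions $\psi_\nu$ are bounded in the Schwartz space.

Let $(y_\nu(s),\eta_\nu(s))$ be the trajectory of the Hamiltonian $a(y,z_0,\eta,0)$ starting from $(y_0,\nu)$. If $T_0$ is small, it stays in the region where $\chi=1$ for $0\leq s\leq t$. We measure the distance from this trajectory by the affine symbols
$$
Z_1=\frac\zeta T,\qquad Z_2=\frac{z-z_0}{T^2},\qquad Z_3=\frac{y-y_\nu(s)}{\sigma t},\qquad Z_4=\frac{\eta-\eta_\nu(s)}\sigma,
$$
and we use the same letters for their quantizations. We assign weight one to $Z_1$ and $Z_2$, and weight two to each component of $Z_3$ and $Z_4$. A \emph{word} is a product of these operators, possibly empty, and its weight is the sum of the weights of its factors. We claim that for every word $W$
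\begin{equation}\label{eq:words}
\norm{W(s)e^{-isH}g_\nu}\lesssim(\lambda^4\theta\sigma^3)^{1/2}\quad\text{for }0\leq s\leq t.
\end{equation}

\emph{Step 2. Proof of \eqref{eq:words}.} At $s=0$ the operators $Z_1,\ldots,Z_4$ act on the profile $\psi_\nu$ as differentiations or multiplications by coordinates, with the coefficients
$$
\theta/T,\qquad(\lambda\theta T^2)^{-1},\qquad(\lambda\sigma^2t)^{-1},\qquad1.
$$
All of them are at most one, so \eqref{eq:words} holds for $s=0$.

Let $\mathcal W_N$ be the class of finite sums of operators $\Op(b)W$, where $b\in S$ and $W$ has weight at most $N$. Up to factors $\pm i$, the commutators of $Z_1,\ldots,Z_4$ with $\Op(b)$ have the symbols
$$
(\lambda T)^{-1}\partial_zb,\qquad(\lambda T^2)^{-1}\partial_\zeta b,\qquad(\lambda\sigma t)^{-1}\partial_\eta b,\qquad(\lambda\sigma)^{-1}\partial_yb,
$$
which again belong to $S$. Hence $\mathcal W_N\mathcal W_{N'}\subset\mathcal W_{N+N'}$. By Lemma \ref{lem:calc}(ii) it also follows that the quantization of $b\in S$ times a monomial of weight $N$ in the $Z_i$ belongs to $\mathcal W_N$.

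Write $\dot W=\partial_sW+i[H,W]$. By Lemma \ref{lem:calc}(ii), the symbols of $\dot Z_1,\ldots,\dot Z_4$ are
\begin{equation}\label{eq:dots}
-\frac{\partial_za}{T},\qquad\frac{\partial_\zeta a}{T^2},\qquad\frac{\partial_\eta a-\partial_\eta a(y_\nu,z_0,\eta_\nu,0)}{\sigma t},\qquad-\frac{\partial_ya-\partial_ya(y_\nu,z_0,\eta_\nu,0)}{\sigma}.
\end{equation}
The first one belongs to $T^{-1}S$. Since $a$ is even in $\zeta$, the second one equals $T^{-1}bZ_1$ with $b\in S$. For the other two, let $c$ be a component of $\partial_\eta a$ or $\partial_ya$. Then $c$ is even in $\zeta$, and $c,\partial_zc\in S$. The Taylor formula, applied successively in $\zeta$, $z$, $y$, and $\eta$, yields symbols $b_i\in S$ such that
\begin{align*}
c-c(y_\nu,z_0,\eta_\nu,0)&=b_1\zeta^2+b_2(z-z_0)+b_3\cdot(y-y_\nu)+b_4\cdot(\eta-\eta_\nu)\\
&=T^2b_1Z_1^2+T^2b_2Z_2+\sigma t\,b_3\cdot Z_3+\sigma b_4\cdot Z_4.
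\end{align*}
Because $T^2\leq\sigma$ and $t\leq T\leq1$, we see from \eqref{eq:dots} that $t\dot Z_1,t\dot Z_2\in\mathcal W_1$ and $t\dot Z_3,t\dot Z_4\in\mathcal W_2$. By the Leibniz rule, $t\dot W\in\mathcal W_N$ for every word of weight $N$.

The function $u_\nu(s)=e^{-isH}g_\nu$ is a Schwartz function, since $H$ is bounded on every polynomially weighted Sobolev space. It satisfies $(\partial_s+iH)Wu_\nu=\dot Wu_\nu$. Let $J(s)$ be the sum of $\norm{Wu_\nu(s)}^2$ over all words of weight at most $N$. As $H$ is self-adjoint, $J'\leq C_Nt^{-1}J$, and \eqref{eq:words} follows from the Gronwall lemma.

\emph{Step 3. Summation.} Let $m_\nu(y)=\langle(y-y_\nu(t))/(\sigma t)\rangle^4$, which is a polynomial in $Z_3(t)$. We apply the embedding $H^2(\R^3;L^2_z)\hookrightarrow L^\infty(\R^3;L^2_z)$, at the scale $(\lambda\sigma)^{-1}$, to $e^{-i\lambda\eta_\nu(t)\cdot y}m_\nu u_\nu(t)$. By \eqref{eq:words},
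$$
m_\nu(y)\norm{u_\nu(t,y,\cdot)}_{L^2_z}\lesssim(\lambda\sigma)^{3/2}(\lambda^4\theta\sigma^3)^{1/2}.
$$
In the variable $z$, the operator $\Pi$ is a convolution with a function of $L^2$ norm $C(\lambda\theta)^{1/2}$. In the variable $y$, it is a convolution with an $L^1$-normalized Schwartz function at the scale $\lambda^{-1}\leq\sigma t$. Hence
\begin{equation}\label{eq:one}
|\Pi u_\nu(t,y,z)|\lesssim\lambda^4\theta\sigma^3\,m_\nu(y)^{-1}.
\end{equation}
By homogeneity, $y_\nu(t)$ depends only on $e=\nu/|\nu|$, and
$$
\frac{y_\nu(t)-y_0}{t}=\frac{G_T(x_0)e}{(G_T(x_0)e\cdot e)^{1/2}}+O(t)
$$
in the $C^1$ norm with respect to $e\in\mathbb S^2$. For small $T_0$ this map is therefore uniformly bi-Lipschitz. So, for fixed $y$ and $R\geq1$, the indices with $|y-y_\nu(t)|\leq R\sigma t$ lie in a cone of aperture $CR\sigma$, and there are $O(R^2/\sigma)$ of them. Summing over dyadic $R$ we get $\sum_\nu m_\nu(y)^{-1}\lesssim\sigma^{-1}$. Together with \eqref{eq:packets} and \eqref{eq:one} this gives $|\Pi e^{-itH}\Pi\delta_{x_0}|\lesssim\lambda^4\theta\sigma^2$.
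\end{proof}

The term $T^4$ in Lemma \ref{lem:kernel} does not decay in time. The next lemma shows that it affects only the small values of the wave.

\begin{lemma}\label{lem:glancing}
Let $2<p_2<\infty$ and $1/p_2+1/q_2=1/2$. There exists $C_1>0$ such that, under \eqref{eq:param}, every normalized wave satisfies
$$
\big\|\big(|\Pi v|-C_1\lambda^2\theta^{1/2}T^2\big)_+\big\|_{L^{p_2}(0,1;L^{q_2})}^{p_2}\lesssim\lambda^3\theta\,T^{-1}.
$$
\end{lemma}

\begin{proof}
We first reduce the equation to first order. Let $b=\chi(\xi)(\zeta^2+G_T\eta\cdot\eta)^{-1/2}$ and
$$
v_\pm=\tfrac12\big(v\pm i\lambda^{-1}\Op(b)v_t\big).
$$
Then $v=v_++v_-$ and $\norm{v_\pm}\lesssim1$. In what follows the error terms are measured in $L^2$. By \eqref{eq:GT} we have $v_{tt}=-\lambda^2(a^2)(x,D/\lambda)v+O(\lambda/T)$. Since $\chi=1$ on the frequencies of $v$, Lemma \ref{lem:calc}(iii) gives
$$
\lambda^{-1}\Op(b)v_{tt}=-Hv+O(1/T),\qquad\Op(a)\Op(b)v_t=v_t+O(1).
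$$
Consequently
\begin{equation}\label{eq:half}
\norm{(\partial_t\pm iH)v_\pm}\lesssim T^{-1}.
\end{equation}

Let $I\subset[0,1]$ be an interval with $|I|\leq T$, and let $F$ be a bounded function with compact support in $I\times\R^4$. We have
$$
\Big\|\int_Ie^{\pm itH}\Pi F(t)\,dt\Big\|^2=\int_I\int_I\big(\Pi e^{\pm i(t-s)H}\Pi F(t),F(s)\big)\,dt\,ds.
$$
If $\lambda|t-s|\geq T^{-4}$, the operator on the right-hand side has $L^1\to L^\infty$ norm $O(\lambda^4\theta T^4)$ by Lemma \ref{lem:kernel}. Otherwise this norm is $O(\lambda^3\theta/|t-s|)$, and interpolation with the $L^2$ bound shows that the $L^{q_2'}\to L^{q_2}$ norm is $O((\lambda^3\theta/|t-s|)^{2/p_2})$. By the Hardy--Littlewood--Sobolev inequality,
$$
\Big\|\int_Ie^{\pm itH}\Pi F(t)\,dt\Big\|\lesssim\mathcal N(F):=(\lambda^3\theta)^{1/p_2}\norm{F}_{L^{p_2'}(I;L^{q_2'})}+\lambda^2\theta^{1/2}T^2\norm{F}_{L^1(I\times\R^4)}.
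$$
We apply this bound to the functions $F\mathbf 1_{\{t>s\}}$, $s\in I$, and use the Duhamel formula for \eqref{eq:half}. This gives
$$
\Big|\int_I(\Pi v,F)\,dt\Big|\leq C_1\mathcal N(F).
$$
Now take $F=\widetilde F\,\Pi v/|\Pi v|$ on the set where $|\Pi v|>C_1\lambda^2\theta^{1/2}T^2$ and $F=0$ elsewhere, with $\widetilde F\geq0$. We obtain
$$
\int_I\int\big(|\Pi v|-C_1\lambda^2\theta^{1/2}T^2\big)_+\widetilde F\,dx\,dt\leq C_1(\lambda^3\theta)^{1/p_2}\norm{\widetilde F}_{L^{p_2'}(I;L^{q_2'})}.
$$
The assertion follows by duality and summation over $O(1/T)$ intervals.
\end{proof}

\subsection{Estimate of the level sets.}
We now combine the two parts, with parameters that depend on the level.

\begin{proposition}\label{prop:model}
Let $p,q$ be as in Theorem \ref{thm:str}. Every normalized wave satisfies $\norm{v}_{L^p(0,1;L^q)}\lesssim\lambda$.
\end{proposition}

\begin{proof}
Let $\rho=p/q=(p-1)/4$, so that $1/3<\rho\leq1/2$. The exponents
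$$
p_1=\tfrac43+2\rho,\qquad p_2=2+2\rho,\qquad q_i=p_i/\rho
$$
satisfy the assumptions of Lemmas \ref{lem:trans} and \ref{lem:glancing}. Let $m_r(t)$ be the measure of the set $\{x:|v(t,x)|>r\lambda^2\}$. By the Bernstein inequality, $m_r=0$ if $r$ exceeds some constant $r_1$. We claim that
\begin{equation}\label{eq:level}
\int_0^1m_r(t)^\rho\,dt\lesssim\lambda^{-p}\,r^{-2\rho-50/27}\quad\text{for }0<r\leq r_1.
\end{equation}
Define $T$ and $\theta$ by
$$
\theta=T^{7/5},\qquad r=4C_1\theta^{1/2}T^2=4C_1T^{27/10}.
$$
Then $r^{-50/27}$ is a constant multiple of $T^{-5}$. Since $m_r$ is nonincreasing in $r$, it suffices to prove \eqref{eq:level} when $T\leq T_0$.

If $T\leq\lambda^{-1/5}$, the Chebyshev inequality in $L^2$ gives
$$
m_r^\rho\leq r^{-2\rho}\lambda^{-4\rho}=\lambda^{1-p}r^{-2\rho}\leq\lambda^{-p}r^{-2\rho}T^{-5}.
$$
If $\lambda^{-1/5}<T\leq T_0$, then $\theta\geq\lambda^{-7/25}$, so \eqref{eq:param} holds. At a point where $|v|>r\lambda^2$, either $|v-\Pi v|>r\lambda^2/2$ or $|\Pi v|-C_1\lambda^2\theta^{1/2}T^2>r\lambda^2/4$. The Chebyshev inequality in $L^{q_1}$ and $L^{q_2}$ and the two lemmas yield
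\begin{align*}
\int_0^1m_r^\rho\,dt&\lesssim(r\lambda^2)^{-p_1}\lambda^{2p_1-4\rho-1}\theta^{-1}+(r\lambda^2)^{-p_2}\lambda^3\theta T^{-1}\\
&=\lambda^{-p}r^{-2\rho}\left(r^{-4/3}\theta^{-1}+r^{-2}\theta T^{-1}\right)\lesssim\lambda^{-p}r^{-2\rho}T^{-5}.
\end{align*}
This proves \eqref{eq:level}. Summing over dyadic $r\leq r_1$ and using $\rho\leq1$, we get
$$
\norm{v}_{L^p(0,1;L^q)}^p\lesssim\int_0^1\Big(\sum_r(r\lambda^2)^qm_r\Big)^\rho dt\leq\sum_r(r\lambda^2)^p\int_0^1m_r^\rho\,dt\lesssim\lambda^p\sum_rr^{\frac{p+1}2-\frac{50}{27}}.
$$
The last series converges because $p>73/27$.
\end{proof}

\subsection{Return to the domain.}
\begin{proof}[Proof of Theorem \ref{thm:str}]
The bound in $C(I;\E)$ is the usual energy estimate. Write the equation as $w_{tt}+A^2w=F+w$. By the Duhamel formula and the Minkowski inequality, it suffices to show that $\norm{e^{\pm itA}g}_{L^p(0,1;L^q)}\lesssim\norm{Ag}$. By complex conjugation, Theorem \ref{thm:LP}, and $p\geq2$, this follows from
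\begin{equation}\label{eq:dyadic}
\norm{u}_{L^p(0,1;L^q)}\lesssim\lambda,\qquad u(t)=e^{itA}g,
\end{equation}
where $\norm{g}=1$ and $g$ lies in the spectral subspace of $A$ corresponding to $[\lambda/2,2\lambda]$. For bounded $\lambda$ this is clear, since $g$ then belongs to a fixed finite dimensional space of smooth functions.

Near a boundary point we use normal coordinates $(y,z)$, where $z$ is the distance to $\partial\Omega$. In them $\Delta$ equals $\partial_z^2+\dv_y(G\nabla_y)$ up to smooth terms of first order, and we extend $G$ to $\R^4$ as required above. Take a finite partition of unity $\{\chi_j\}_{j\geq0}$ with $\chi_0\in C_c^\infty(\Omega)$, in which each $\chi_j$ with $j\geq1$ is supported in such a chart and is independent of $z$ for small $z$. For $j\geq1$ let $E_ju$ be the extension of $\chi_ju$ to $\R^4$ which is odd in $z$ in the Dirichlet case and even in the Neumann case. Put $E_0u=\chi_0u$, with $G$ equal to the identity.

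Thanks to the boundary condition, $E_ju(t)\in H^2(\R^4)$ and $\norm{LE_ju}\lesssim\norm{u}_{H^1}\lesssim\lambda$. Let
$$
Q=\beta_0\big(D/(K\lambda)\big)-\beta_0\big(KD/(2\lambda)\big),
$$
where $\beta_0\in C_c^\infty(B_1)$ is real and equals $1$ on $B_{1/2}$. By the remark after \eqref{eq:comm}, $QE_ju$ is a normalized wave up to a constant factor depending on $K$.

It remains to choose $K$. The operator $E_j$ maps $V$ to $H^1(\R^4)$ and its adjoint maps $H^1(\R^4)$ to $V$. Hence $\norm{E_jg}_{H^{\pm1}}\lesssim\norm{A^{\pm1}g}$. Let $\psi\in C_c^\infty(0,\infty)$ equal $1$ on $[1/2,2]$. The symbol of $1-Q$ vanishes for $2\lambda/K\leq|\xi|\leq K\lambda/2$, so
$$
\norm{(1-Q)E_j\psi(A/\lambda)}_{L^2\to L^2}\leq CK^{-1}\quad\text{for }\lambda\geq K,
$$
with $C$ independent of $K$. By Theorem \ref{thm:LP}, the same operators are bounded on $L^{2q}$ uniformly in $K$ and $\lambda$. By interpolation, their norms on $L^q$ are $O(K^{-c})$ for some $c>0$. Therefore
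$$
\norm{u(t)}_{L^q}\leq C\sum_j\norm{E_ju(t)}_{L^q}\leq C\sum_j\norm{QE_ju(t)}_{L^q}+CK^{-c}\norm{u(t)}_{L^q}.
$$
We fix $K$ so large that the last term can be absorbed. Then \eqref{eq:dyadic} follows from Proposition \ref{prop:model}.
\end{proof}

\section{Shatah--Struwe solutions and their a priori estimates.}\label{sec:5}
\subsection{Local solutions.}
We denote the energy density by $e=\frac12u_t^2+\frac12|\nabla u|^2+\frac14u^4$, and we write the equation as
\begin{equation}\label{eq:F}
\Box u+u^3=F,\qquad F=f(t,\cdot,u)-\gamma u_t.
\end{equation}

\begin{remark}\label{rem:approx}
Multiplier identities will be justified as follows. Let $u$ be a Shatah--Struwe solution, and let $u^N$ be its projection on the first $N$ eigenfunctions of $A$. This function is smooth in $x$, satisfies the boundary condition, and has an absolutely continuous time derivative. Applying \eqref{eq:str} to $u-u^N$, we see that on compact time intervals $(u^N,u^N_t)\to(u,u_t)$ in $C(\E)$ and $u^N\to u$ in $L^3(L^6)$. Hence $\Box u^N+(u^N)^3\to F$ in $L^1(L^2)$.
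\end{remark}

The next result is standard, cf.\ \cite[Section 3]{BSS}.

\begin{proposition}\label{prop:local}
Assume (H1)--(H3). For every $(u_0,u_1)\in\E$, problem \eqref{eq:prblm} has a unique maximal Shatah--Struwe solution, defined on $[0,T_{\max})$. On compact subintervals it depends continuously on the data. If $T_{\max}<\infty$, then
$$
\sup_{t<T_{\max}}\norm{(u(t),u_t(t))}_\E<\infty,\qquad F\in L^1(0,T_{\max};L^2),\qquad u\notin L^3(0,T_{\max};L^6).
$$
\end{proposition}

\begin{proof}
Let $\norm{u}_I=\norm{(u,u_t)}_{C(I;\E)}+\norm{u}_{L^3(I;L^6)}$. We have
\begin{equation}\label{eq:diff}
\norm{u^3-v^3}_{L^1(I;L^2)}\lesssim\big(\norm{u}^2_{L^3(I;L^6)}+\norm{v}^2_{L^3(I;L^6)}\big)\norm{u-v}_{L^3(I;L^6)}.
\end{equation}
On a short interval the free wave with the given data is small in $L^3(L^6)$. By \eqref{eq:str}, \eqref{eq:diff}, and (H1)--(H3), the Duhamel map is then a contraction on a set of functions which are bounded in $C(\E)$ and small in $L^3(L^6)$. This gives local existence.

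Let $u$ and $v$ be two solutions and let $d=v-u$. Split a compact interval into finitely many intervals $I=[t_0,t_1]$ for which $|I|$ and $\norm{u}_{L^3(I;L^6)}$ are small. On each of them
$$
\norm{d}_{[t_0,t]}\leq C\big(\norm{(d(t_0),d_t(t_0))}_\E+\norm{d}_{[t_0,t]}^2+\norm{d}_{[t_0,t]}^3\big).
$$
Since the left-hand side is continuous in $t$, uniqueness and continuous dependence follow.

By Remark \ref{rem:approx}, the energy $\mathcal H=\int_\Omega e\,dx$ satisfies $\mathcal H'=(F,u_t)$. By (H3) we have $\norm{F}\leq\norm{f(t,\cdot,0)}+C(1+\mathcal H^{1/2})$. The Gronwall lemma now gives the first two assertions on $T_{\max}$. If $u\in L^3(0,T_{\max};L^6)$, then $\Box u\in L^1(0,T_{\max};L^2)$. In that case $(u,u_t)$ has a limit in $\E$ at $T_{\max}$ and the solution can be extended, a contradiction.
\end{proof}

\subsection{Non-concentration of the potential energy.}\label{sec:cone}
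Suppose that $T_{\max}<\infty$ and fix $x_0\in\overline\Omega$. We move $x_0$ to the origin and replace $t$ by $T_{\max}-t$. Thus $u$ solves $\Box u+u^3=F$ on $(0,T_{\max}]$, its energy is bounded, and $F\in L^1(0,T_{\max};L^2)$. Constants may now depend on these bounds.

For $\delta\geq0$ and $0<s<t$, with $t+\delta$ small, define
$$
\mathcal H_\delta(t)=\int_{\Omega\cap B_{t+\delta}}e\,dx,\qquad\Fl_\delta(s,t)=\mathcal H_\delta(t)-\mathcal H_\delta(s)-\int_s^t\int_{\Omega\cap B_{r+\delta}}Fu_t\,dx\,dr.
$$
Put $\omega=x/|x|$, $N=\nabla u+\omega u_t$, and $j=\frac12|N|^2+\frac14u^4$. For a regular function satisfying the boundary condition, the energy identity reads
$$
\Fl_\delta(s,t)=\int_s^t\int_{\Omega\cap\partial B_{r+\delta}}j\,dS\,dr.
$$
By Remark \ref{rem:approx}, $\Fl_\delta\geq0$ also for our solution. So $\Fl_0(s,t)$ is the increment of a bounded nondecreasing function, and
\begin{equation}\label{eq:flux}
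\lim_{t\to0}\ \sup_{0<s<t}\Fl_0(s,t)=0.
\end{equation}

\begin{lemma}\label{lem:morawetz}
We have $\displaystyle\lim_{t\to0}\int_{\Omega\cap B_t}u(t)^4\,dx=0$.
\end{lemma}

\begin{proof}
We use a vector field $X$, defined near the origin, which is tangent to $\partial\Omega$ and satisfies
$$
X=x+O(|x|^2),\qquad\nabla X=\operatorname{Id}+O(|x|).
$$
If $0\in\Omega$ we take $X=x$. If $0\in\partial\Omega$ we take $X=x-(x\cdot\nabla d-d)\nabla d$, where $d$ is the signed distance to $\partial\Omega$. Write $\Omega_r=\Omega\cap B_r$ and $S_r=\Omega\cap\partial B_r$. We will prove that for small $t$ and $0<s<t/2$
\begin{equation}\label{eq:mor}
\int_{\Omega_t}u(t)^4\,dx\lesssim\frac st+t+\norm{F}_{L^1(s,t;L^2)}+\Fl^{1/2}+\Fl,\qquad\Fl=\Fl_0(s,t).
\end{equation}
The lemma then follows from \eqref{eq:flux} by letting first $s\to0$ and then $t\to0$. All terms in \eqref{eq:mor} are stable under the approximation of Remark \ref{rem:approx}, so we may assume that $u$ is regular.

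Let $Mu=tu_t+X\cdot\nabla u+\frac32u$ and $\Lambda=\frac12u_t^2-\frac12|\nabla u|^2-\frac14u^4$. A direct computation gives
\begin{equation}\label{eq:identity}
F\,Mu=\partial_t\mathcal Q-\dv\mathcal P+\mathcal R,
\end{equation}
where
\begin{gather*}
\mathcal Q=te+u_t\big(X\cdot\nabla u+\tfrac32u\big),\qquad\mathcal P=Mu\,\nabla u+\Lambda X,\\
\mathcal R=-e+\Lambda\dv X+\nabla X\,\nabla u\cdot\nabla u+\tfrac32\big(|\nabla u|^2-u_t^2+u^4\big)=\tfrac14u^4+O(|x|e).
\end{gather*}
On $\partial\Omega$ we have $\mathcal P\cdot\mathbf n=0$. Indeed, $X\cdot\mathbf n=0$, while $Mu=0$ in the Dirichlet case and $\partial_{\mathbf n}u=0$ in the Neumann case.

On $S_r$ at time $r$ we substitute $\nabla u=N-\omega u_t$ and $\Lambda=u_tN\cdot\omega-j$. This gives
$$
\mathcal Q+\mathcal P\cdot\omega=(r-X\cdot\omega)j+\big(X\cdot N+\tfrac32u\big)N\cdot\omega=O\big(rj+j^{3/4}\big).
$$
The lateral surface of the cone has measure $O(t^4)$, so the integral of this expression over it is $O(t\Fl+t\Fl^{3/4})$. By the H\"older inequality $\norm{u}_{L^2(\Omega_r)}\lesssim r$. Hence $\norm{Mu(r)}_{L^2(\Omega_r)}\lesssim r$ and $\int_{\Omega_s}|\mathcal Q(s)|\,dx\lesssim s$. Integrating \eqref{eq:identity} over the part of the cone between the times $s$ and $t$, we obtain
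\begin{equation}\label{eq:upper}
\int_{\Omega_t}\mathcal Q(t)\,dx\leq C\big(s+t^2+t\norm{F}_{L^1(s,t;L^2)}+t\Fl+t\Fl^{3/4}\big).
\end{equation}

We turn to the lower bound. Completing the square in $u_t$, we have
$$
\mathcal Q\geq\frac t4u^4+\frac t2|\nabla u|^2-\frac1{2t}\big(X\cdot\nabla u+\tfrac32u\big)^2.
$$
Moreover,
$$
\big(X\cdot\nabla u+\tfrac32u\big)^2=(X\cdot\nabla u)^2+\tfrac32\dv(u^2X)+\big(\tfrac94-\tfrac32\dv X\big)u^2.
$$
In $\Omega_t$ the last term is nonpositive and $|X|^2\leq t^2(1+Ct)$. Therefore
\begin{equation}\label{eq:lower}
\int_{\Omega_t}\mathcal Q(t)\,dx\geq\frac t4\int_{\Omega_t}u^4\,dx-Ct^2-\frac3{4t}\int_{S_t}u^2X\cdot\omega\,dS.
\end{equation}
To estimate the last integral, put $\tilde u(x)=u(|x|,x)$ on $U=\Omega_t\setminus\Omega_{t/2}$. Then $\nabla\tilde u=N$, so $\int_U(\frac12|\nabla\tilde u|^2+\frac14\tilde u^4)\,dx\leq\Fl$. The divergence theorem for the field $(2|x|/t-1)\tilde u^2X$ gives
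$$
\int_{S_t}u^2X\cdot\omega\,dS\lesssim\int_U\big(\tilde u^2+t|\tilde u||\nabla\tilde u|\big)dx\lesssim t^2\big(\Fl^{1/2}+\Fl^{3/4}\big).
$$
Combining this with \eqref{eq:upper} and \eqref{eq:lower} we get \eqref{eq:mor}.
\end{proof}

The smallness persists in a slightly larger cone.

\begin{lemma}\label{lem:larger}
For every $\epsilon>0$ there exist $0<t_1\leq\min\{1,T_{\max}\}$ and $\delta>0$ such that
$$
\int_{\Omega\cap B_{t+\delta}}u(t)^4\,dx\leq\epsilon\quad\text{for all }t\in(0,t_1].
$$
\end{lemma}

\begin{proof}
Since $\Fl_\delta(t,t_1)\geq0$, for $0<t\leq t_1$ we have
$$
\mathcal H_\delta(t)-\mathcal H_0(t)\leq\mathcal H_\delta(t_1)-\mathcal H_0(t_1)+\Fl_0(t,t_1)+C\norm{F}_{L^1(0,t_1;L^2)}.
$$
By \eqref{eq:flux} and Lemma \ref{lem:morawetz}, we can choose $t_1$ such that for all $t\leq t_1$ the last two terms add up to at most $\epsilon/16$ and $\int_{\Omega\cap B_t}u(t)^4\,dx\leq\epsilon/2$. Next we choose $\delta$ such that $\mathcal H_\delta(t_1)-\mathcal H_0(t_1)\leq\epsilon/16$. The integral of $u(t)^4$ over $\Omega\cap(B_{t+\delta}\setminus B_t)$ is then at most $4(\mathcal H_\delta(t)-\mathcal H_0(t))\leq\epsilon/2$.
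\end{proof}

\section{Global existence.}\label{sec:6}
We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^4$ be any bounded domain with smooth boundary, and assume (H1)--(H3). For either boundary condition and every $(u_0,u_1)\in\E$, problem \eqref{eq:prblm} has a unique Shatah--Struwe solution on $[0,\infty)$. For every $\tau>0$, the functions $(u,u_t)\in C([0,\tau];\E)$ and $u\in L^3(0,\tau;L^6)$ depend continuously on $(u_0,u_1)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:local} we only need to exclude $T_{\max}<\infty$. Assume that this happens, fix $x_0\in\overline\Omega$, and use the coordinates of Section \ref{sec:cone}. For $\epsilon>0$, to be chosen below, take $t_1$ and $\delta$ from Lemma \ref{lem:larger} and put
$$
\mathcal K=\{(t,x)\in(0,t_1]\times\Omega:\ |x|<t+\delta\}.
$$
Let $w$ solve on $(0,t_1]$ the linear problem
$$
\Box w=F-\mathbf 1_{\mathcal K}u^3,\qquad(w(t_1),w_t(t_1))=(u(t_1),u_t(t_1)),
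$$
with the same boundary condition. The difference $u-w$ has zero data at $t_1$, and $\Box(u-w)$ vanishes in $\mathcal K$. By the finite speed of propagation, $u=w$ in $\mathcal K$. In particular $|\mathbf 1_{\mathcal K}u|\leq|w|$.

For $s\in(0,t_1]$ define
$$
Y(s)=\norm{w}_{L^{14/5}(s,t_1;L^{56/9})}.
$$
This function is finite by Theorem \ref{thm:str}, because $u^3\in L^1(s,t_1;L^2)$. It is continuous and $Y(t_1)=0$. By \eqref{eq:interp} and Lemma \ref{lem:larger},
$$
\norm{\mathbf 1_{\mathcal K}u^3}_{L^1(s,t_1;L^2)}=\int_s^{t_1}\norm{\mathbf 1_{\mathcal K}u}_{L^6}^3\,dt\leq\epsilon^{1/20}\,Y(s)^{14/5}.
$$
Hence Theorem \ref{thm:str} gives
$$
Y(s)\leq C_2+C_2\,\epsilon^{1/20}\,Y(s)^{14/5}.
$$
The constant $C_2>0$ depends only on $\Omega$, the bound of the energy, and $\norm{F}_{L^1(0,T_{\max};L^2)}$. In particular it does not depend on $\epsilon$, $t_1$, $\delta$, or $s$.

Choose $\epsilon$ such that $\epsilon^{1/20}(2C_2)^{14/5}\leq1/2$. Then $Y(s)\leq2C_2$ implies $Y(s)\leq3C_2/2$, and by continuity $Y\leq2C_2$ on $(0,t_1]$. It follows that $\mathbf 1_{\mathcal K}u\in L^3(0,t_1;L^6)$.

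In the original coordinates this means that every $x_0\in\overline\Omega$ has a neighborhood $\mathcal O$ such that $u\in L^3(0,T_{\max};L^6(\Omega\cap\mathcal O))$. Since $\overline\Omega$ is compact, $u\in L^3(0,T_{\max};L^6)$. This contradicts Proposition \ref{prop:local}.
\end{proof}

\begin{corollary}\label{cor:ext}
Let $\Omega\subset\R^4$ be the exterior of any compact set with smooth boundary. Let $u_0\in L^4$ and $\nabla u_0,u_1\in L^2$, with $u_0=0$ on $\partial\Omega$ in the Dirichlet case. Then \eqref{eq:cons}, with either boundary condition, has a unique global solution with these data such that $(u,u_t)\in C([0,\infty);(\dot H^1\cap L^4)\times L^2)$ and $u\in L^3_{loc}([0,\infty);L^6)$.
\end{corollary}

\begin{proof}
Uniqueness follows from \eqref{eq:diff} and the version of \eqref{eq:bss} for exterior domains \cite[Section 3]{BSS}. For existence, let the obstacle lie in $B_R$ and fix $\tau>0$. Let $u^{in}$ be the solution given by Theorem \ref{thm:main} in $\Omega\cap B_{R+2\tau+4}$, with the data cut off so that they are unchanged in $B_{R+2\tau+3}$. Let $u^{out}$ be the global solution in $\R^4$ given by \cite{SS94}, with data equal to $(u_0,u_1)$ outside $B_{R+1}$.

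The free Strichartz estimate, the finite speed of propagation, and \eqref{eq:diff} give uniqueness in backward light cones which avoid the boundary. Hence $u^{in}=u^{out}$ for $0\leq t\leq\tau$ and $R+\tau+1<|x|<R+\tau+3$. Gluing the two functions along this shell, we obtain a solution on $[0,\tau]$.
\end{proof}

\section{Appendix.}\label{sec:7}
\subsection{Linear estimates.}
The first result is the Strichartz estimate for smooth coefficients, see \cite{Kap,MSS,Tataru}.

\begin{theorem}\label{thm:smooth}
Let $P=-\dv(\mathbf g\nabla)$ on $\R^4$, where the matrix $\mathbf g$ is smooth, symmetric, positive definite, and constant outside a compact set. Let $2<p<\infty$, $2/p+3/q=3/2$, $\kappa=2-4/q-1/p$, and $\varphi\in C_c^\infty(\R^4\setminus\{0\})$. If $|I|\leq1$, $t_0\in I$, and $\lambda\geq1$, then
$$
\norm{\varphi(D/\lambda)w}_{L^p(I;L^q)}\lesssim\lambda^{\kappa-1}\left(\norm{\nabla_{t,x}w(t_0)}+\norm{w_{tt}+Pw}_{L^1(I;L^2)}\right).
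$$
\end{theorem}

The second one is the Christ--Kiselev lemma \cite{CK}, in the form given in \cite[Lemma 3.1]{SmSo00}.

\begin{theorem}\label{thm:CK}
Let $k(t,s)$ be a continuous function on $I\times I$ whose values are bounded operators between Banach spaces $X_1$ and $X_2$, and let $1\leq r<p\leq\infty$. If the operator $F\mapsto\int_Ik(t,s)F(s)\,ds$ has norm $B$ from $L^r(I;X_1)$ to $L^p(I;X_2)$, then the operator obtained by restricting the integral to $s<t$ has norm at most $C_{p,r}B$.
\end{theorem}

The heat kernels of the Dirichlet and Neumann Laplacians on $\Omega$ satisfy Gaussian upper bounds. The next result therefore follows from the spectral multiplier theorem of \cite{DOS}; see also \cite{IP}.

\begin{theorem}\label{thm:LP}
Let $\psi\in C_c^\infty(0,\infty)$. For $1<r<\infty$ the operators $\psi(A/\lambda)$ are bounded on $L^r(\Omega)$ uniformly in $\lambda\geq1$. If moreover $\sum_{j\geq0}\psi(2^{-j}s)=1$ for $s\geq1$, then for $2\leq q<\infty$
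$$
\norm{g}_{L^q}^2\lesssim\sum_{j\geq0}\norm{\psi(2^{-j}A)g}_{L^q}^2.
$$
\end{theorem}

\subsection{Symbolic calculus.}
Recall that $\Op(b)=b^w(x,D/\lambda)$. By $b(x,D/\lambda)$ we denote the left quantization.

\begin{lemma}\label{lem:calc}
The following statements hold uniformly in $\lambda\geq1$.
\begin{itemize}
\item[(i)] If $|\partial_x^\alpha\partial_\xi^{\alpha'}b|\leq C_{\alpha\alpha'}\lambda^{|\alpha|}$ for all $\alpha,\alpha'$, then $\Op(b)$ is bounded on $L^2(\R^4)$.
\item[(ii)] If $\ell$ is an affine function of $(x,\xi)$, then
\begin{gather*}
i\lambda[\Op(b),\Op(\ell)]=\Op(\partial_\xi b\cdot\partial_x\ell-\partial_xb\cdot\partial_\xi\ell),\\
\Op(b\ell)=\Op(b)\Op(\ell)+\tfrac12[\Op(\ell),\Op(b)].
\end{gather*}
\item[(iii)] Let $b$ and $c$ vanish for $\xi$ outside a fixed compact set, and let their derivatives $\partial_x^\alpha\partial_\xi^{\alpha'}$ with $|\alpha|\leq1$ be bounded uniformly in $\lambda$. Then $\Op(b)-b(x,D/\lambda)$ and $\Op(b)\Op(c)-\Op(bc)$ have norm $O(\lambda^{-1})$ on $L^2(\R^4)$.
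\end{itemize}
\end{lemma}

\begin{proof}
After the change of variables $x\mapsto\lambda x$, statement (i) is the Calder\'on--Vaillancourt theorem. Statement (ii) is the exact composition formula for an affine symbol. For both see \cite[Chapter 4]{Zworski}.

In (iii) the kernel of $\Op(b)$ is $\lambda^4k_b(\frac{x+x'}2,\lambda(x-x'))$. The function $k_b$ and its gradient in the first argument decay rapidly in the second argument. In the kernels of $\Op(b)$ and $\Op(b)\Op(c)$ at $(x,x')$, replace the first argument of every factor by $x$. This produces the kernels of $b(x,D/\lambda)$ and $(bc)(x,D/\lambda)$, with errors $O(\lambda^3\langle\lambda(x-x')\rangle^{-5})$. The Schur test completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} J. Bana\'skiewicz, P. Kalita, \emph{Convergence of non-autonomous attractors for subquintic weakly damped wave equation}, arXiv preprint, January 2021.
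\bibitem{BSS} M. D. Blair, H. F. Smith, C. D. Sogge, \emph{Strichartz estimates for the wave equation on manifolds with boundary}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 1817--1829.
\bibitem{BLP} N. Burq, G. Lebeau, F. Planchon, \emph{Global existence for energy critical waves in 3-D domains}, J. Amer. Math. Soc. 21 (2008), 831--845.
\bibitem{BP} N. Burq, F. Planchon, \emph{Global existence for energy critical waves in 3-D domains: Neumann boundary conditions}, Amer. J. Math. 131 (2009), 1715--1742.
\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.
\bibitem{DOS} X. T. Duong, E. M. Ouhabaz, A. Sikora, \emph{Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. 196 (2002), 443--485.
\bibitem{Grillakis} M. G. Grillakis, \emph{Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity}, Ann. of Math. 132 (1990), 485--509.
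\bibitem{Huxley} M. N. Huxley, \emph{On the difference between consecutive primes}, Invent. Math. 15 (1972), 164--170.
\bibitem{ILLP} O. Ivanovici, R. Lascar, G. Lebeau, F. Planchon, \emph{Dispersion for the wave equation inside strictly convex domains II: the general case}, Ann. PDE 9 (2023), Paper No. 14.
\bibitem{ILP} O. Ivanovici, G. Lebeau, F. Planchon, \emph{Dispersion for the wave equation inside strictly convex domains I: the Friedlander model case}, Ann. of Math. 180 (2014), 323--380.
\bibitem{IP} O. Ivanovici, F. Planchon, \emph{Square function and heat flow estimates on domains}, Comm. Partial Differential Equations 42 (2017), 1447--1466.
\bibitem{IS} O. Ivanovici, D. S\'anchez Sanz, \emph{Dispersion for the wave equation with Neumann boundary condition inside general strictly convex domains}, arXiv:2609.40114.
\bibitem{KSZ} V. Kalantarov, A. Savostianov, S. Zelik, \emph{Attractors for damped quintic wave equations in bounded domains}, Ann. Henri Poincar\'e 17 (2016), 2555--2584.
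\bibitem{Kap} L. Kapitanski, \emph{Some generalizations of the Strichartz--Brenner inequality}, Leningrad Math. J. 1 (1990), 693--726.
\bibitem{KST} H. Koch, H. F. Smith, D. Tataru, \emph{Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics}, Amer. J. Math. 136 (2014), 1629--1663.
\bibitem{KT} H. Koch, D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005), 217--284.
\bibitem{MSS} G. Mockenhaupt, A. Seeger, C. D. Sogge, \emph{Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates}, J. Amer. Math. Soc. 6 (1993), 65--130.
\bibitem{SS93} J. Shatah, M. Struwe, \emph{Regularity results for nonlinear wave equations}, Ann. of Math. 138 (1993), 503--518.
\bibitem{SS94} J. Shatah, M. Struwe, \emph{Well-posedness in the energy space for semilinear wave equations with critical growth}, Internat. Math. Res. Notices (1994), 303--309.
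\bibitem{SmSo95} H. F. Smith, C. D. Sogge, \emph{On the critical semilinear wave equation outside convex obstacles}, J. Amer. Math. Soc. 8 (1995), 879--916.
\bibitem{SmSo00} H. F. Smith, C. D. Sogge, \emph{Global Strichartz estimates for nontrapping perturbations of the Laplacian}, Comm. Partial Differential Equations 25 (2000), 2171--2183.
\bibitem{SmSo07} H. F. Smith, C. D. Sogge, \emph{On the $L^p$ norm of spectral clusters for compact manifolds with boundary}, Acta Math. 198 (2007), 107--153.
\bibitem{Struwe} M. Struwe, \emph{Globally regular solutions to the $u^5$ Klein--Gordon equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 15 (1988), 495--513.
\bibitem{Tataru} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002), 419--442.
\bibitem{Zworski} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, American Mathematical Society, 2012.
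\end{thebibliography}
\end{document}
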